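# Maximum likelihood for Gibbs processes is asymptotically normal at almost every parameter

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider an exponential family of finite-range Gibbs point processes or Markov random fields, observed in a growing window, with the likelihood taken conditionally on the boundary. We prove that, for Lebesgue-almost every parameter and every stationary Gibbs measure of finite mean energy, the log likelihood is asymptotically quadratic. The studentized maximum likelihood estimator is asymptotically normal, and Wilks' theorem and the parametric bootstrap are valid. No mixing, uniqueness, low-density or correlation assumption is made. At every parameter, under an ergodic Gibbs measure, the local log likelihood is asymptotically quadratic as soon as it is bounded in probability. The planar Ising model shows that an exceptional set is necessary.

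## 1. Introduction

Geyer [9] argues that the maximum likelihood estimator (MLE) is approximately normal because the log likelihood is approximately quadratic, and he takes quadraticity as his hypothesis. His motivating example is the Strauss point process, for which simulations [10] showed a normal MLE at a parameter that no theorem covered. We prove that his hypothesis holds for stationary finite-range Gibbs models at almost every parameter, however strong the interaction.

**Previous results.** For Gibbs point processes, asymptotic normality of the MLE was proved by Mase [17] for sparse patterns and by Jensen [13] in Dobrushin's uniqueness region. The lattice results [12, 16] also rest on weak dependence. More is known for solvable models, such as the planar Ising model [20] and the Curie–Weiss model [2].

Dereudre and Lavancier [5] proved consistency of the MLE without weak dependence. They call its asymptotic distribution "a challenging open question", and they record the common belief that it is more efficient than other estimators. Recent work has enlarged the regions where central limit theorems [11] or spatial mixing [8] are available, but for the Strauss and hard-sphere processes these regions exclude large activities. Normality regardless of phase transitions was known for pseudolikelihood estimators [3, 14]. Their estimating functions are sums of local, conditionally centred terms, which the likelihood score is not.

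**New results.** Theorem 1 gives normality and efficiency of the MLE wherever the pressure has second differences of order $|t|^2$. By convexity, this is almost everywhere. Theorem 2 applies at every parameter and gives a necessary and sufficient condition for quadraticity. Theorem 3 treats smooth nonlinear parametrizations.

**Method.** Conditional Fisher information is superadditive over separated regions. If the information per unit volume is bounded, large blocks therefore carry almost all of it, and the score is close to a sum of conditionally independent terms. A second superadditive quantity, the conditional cumulant function, is bounded by a second difference of the pressure (Proposition 3). This bounds the information and also controls the local exponential moments. The latter is essential, because a normal score does not imply a normal MLE (Section 7).

Conditioning on separating corridors goes back to Besag's coding method [1]. Our central limit step is a multidimensional version of an idea of Peligrad [19], who centred sums along a Markov chain by conditioning on both endpoints. Newman [18] derived normality from finite susceptibility under the FKG inequalities.

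## 2. Setting and results

### Models

Let $G$ be $\mathbb R^d$ or $\mathbb Z^d$, with the sup-norm distance and with Lebesgue or counting measure $|\cdot|$. A configuration $\omega$ is a locally finite counting measure on $G$. Its points may carry marks in a standard Borel probability space.

Write $\omega_A$ for the restriction to $A$, $\mathcal F_A$ for the σ-field it generates, and $\tau_u\omega$ for the translate by $-u$. Let $N(x)$ be the number of points of a finite configuration $x$. For bounded Borel $A$, let $\lambda_A$ be $e^{|A|}$ times the law of the independently marked unit-rate Poisson process on $A$. Thus $\lambda_A(\{\emptyset\})=1$, and $\lambda$ factorizes over disjoint sets.

Let $\Theta\subset\mathbb R^k$ be open and convex. A finite configuration has weight
$$
w_\theta(x)=1_{\mathcal A}(x)e^{H_\theta(x)},\qquad H_\theta=T_0+\theta\cdot T ,
$$
where $\mathcal A$ is the set of admissible configurations. We assume the following.

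- **(A1) Invariance.** $\mathcal A,T_0,T$ are measurable and translation invariant. The set $\mathcal A$ contains $\emptyset$ and is closed under deleting points. Both $T_0$ and $T$ vanish at $\emptyset$.
- **(A2) Finite range.** There is an integer $R\ge1$ with the following property. If $x+y\in\mathcal A$, $y+z\in\mathcal A$ and $\operatorname{dist}(x,z)\ge R$, then $x+y+z\in\mathcal A$ and, for $F=T_0$ and $F=T$,
$$F(x+y+z)-F(y+z)=F(x+y)-F(y).$$
- **(A3) Stability.** For each $\theta\in\Theta$ there is $b_\theta<\infty$ with $H_\theta\le b_\theta N$ on $\mathcal A$.
- **(A4) Identifiability.** For some bounded Borel set $A_0$, no nonzero $a\in\mathbb R^k$ satisfies $a\cdot T=0$ $\lambda_{A_0}$-almost everywhere on $\mathcal A$.

We consider only configurations whose bounded restrictions are admissible. For bounded Borel $\Lambda$, put $\Lambda^+=\{u:\operatorname{dist}(u,\Lambda)<R\}$ and $y=\omega_{\Lambda^+\setminus\Lambda}$. For $F=T$ or $F=H_\theta$, define
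$$
F_\Lambda(\omega)=F(\omega_\Lambda+y)-F(y),\qquad
c_\Lambda(\theta,\omega)=\log\int\frac{w_\theta(x+y)}{w_\theta(y)}\,\lambda_\Lambda(dx).
$$
By (A2), enlarging $\Lambda^+$ changes neither quantity. The empty configuration and (A3) give $0\le c_\Lambda<\infty$.

Let $\gamma_\Lambda^\theta(\cdot\mid\omega)$ be the law of $x$ obtained by normalizing this integrand. A probability measure $\mu$ is a Gibbs measure at $\theta$ if $\gamma_\Lambda^\theta$ is the conditional law of $\omega_\Lambda$ given $\mathcal F_{\Lambda^c}$, for every $\Lambda$. Let $\mathcal G(\theta)$ be the set of stationary Gibbs measures for which $T_0(\omega_A)$ and $T(\omega_A)$ are integrable for every bounded Borel $A$.

**Examples.** The Strauss process has $T=(N,-s)$ and $\Theta=\mathbb R\times(0,\infty)$, where $s$ counts pairs within a fixed distance. The hard-sphere, multitype Strauss, area-interaction and Geyer saturation processes are also covered. So are finite-state, finite-range lattice models such as the Ising and Potts models: call one state "empty" and use the others as marks.

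In all these examples the conditional intensity is bounded, so $\mu(N(\omega_A)=m)\le(C|A|)^m/m!$. The integrability condition is then automatic. For existence of stationary Gibbs measures see [4, 7].

### The likelihood

Let $\Lambda_n$ be bounded Borel windows with $v_n=|\Lambda_n|\to\infty$ and $\operatorname{diam}(\Lambda_n)^d=O(v_n)$. Assume that, for every $r$, the points within distance $r$ of both $\Lambda_n$ and its complement have measure $o(v_n)$. Dilates of a convex body qualify.

We observe $\omega$ in $\Lambda_n^+$ and use the conditional, or border-corrected, log likelihood
$$
l_n(\theta)=\theta\cdot T_{\Lambda_n}(\omega)-c_{\Lambda_n}(\theta,\omega).
$$
Let $\hat\theta_n$ be its maximizer on $\Theta$, defined arbitrarily if there is none.

Fix the true parameter $\theta$ and $\mu\in\mathcal G(\theta)$. Write $E$ for expectation under $\mu$, $E_\Lambda$ for integration against $\gamma^\theta_\Lambda$, and $E_n=E_{\Lambda_n}$. The score, information and cumulant function are
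$$
S_\Lambda=T_\Lambda-E_\Lambda T_\Lambda,\qquad
K_\Lambda=E_\Lambda S_\Lambda S_\Lambda^\top,\qquad
\kappa_\Lambda(t)=\log E_\Lambda e^{t\cdot S_\Lambda}\ge0 .
$$
The function $\kappa_\Lambda$ is finite and smooth on $\Theta-\theta$. Put $X_n=S_{\Lambda_n}/\sqrt{v_n}$ and $\psi_n(h)=\kappa_{\Lambda_n}(h/\sqrt{v_n})$. The local log likelihood is
$$
q_n(h):=l_n(\theta+h/\sqrt{v_n})-l_n(\theta)=h\cdot X_n-\psi_n(h). \tag{1}
$$

### Results

For positive integers $L$, let $Q_L=[0,L)^d\cap G$ and $Z_L(\theta)=\int w_\theta\,d\lambda_{Q_L}$. The pressure is
$$
p(\theta)=\lim_{L\to\infty}L^{-d}\log Z_L(\theta).
$$
The limit exists because (A2) gives $Z_L\ge Z_m^{\lfloor L/(m+R)\rfloor^d}$. It is finite by (A3) and convex by Hölder's inequality.

Call $\theta$ **regular** if
$$
D(t):=p(\theta+t)+p(\theta-t)-2p(\theta)=O(|t|^2)\qquad(t\to0).
$$
By Alexandrov's theorem, a finite convex function has a second-order Taylor expansion at almost every point. Hence almost every $\theta$ is regular. A regular parameter may have several Gibbs measures.

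**Theorem 1.** *Assume (A1)–(A4). Let $\theta$ be regular, as Lebesgue-almost every $\theta\in\Theta$ is, and let $\mu\in\mathcal G(\theta)$. There is a translation-invariant, almost surely positive definite random matrix $\mathcal I$, not depending on the windows and constant if $\mu$ is ergodic, such that the following hold.*

1. *The conditional law of $X_n$ given $\mathcal F_{\Lambda_n^c}$ converges weakly, in probability, to $N(0,\mathcal I)$. Moreover
$$q_n(h)-\bigl(h\cdot X_n-\tfrac12h^\top\mathcal Ih\bigr)\to0$$
in probability, uniformly on compact sets, together with all derivatives.*
2. *The MLE exists with probability tending to one, and*
$$\sqrt{v_n}(\hat\theta_n-\theta)=\mathcal I^{-1}X_n+o_P(1).$$
3. *The Wald and Wilks limits hold:*
$$\bigl(-\nabla^2l_n(\hat\theta_n)\bigr)^{1/2}(\hat\theta_n-\theta)\Rightarrow N(0,\mathrm{Id}),\qquad 2\bigl(l_n(\hat\theta_n)-l_n(\theta)\bigr)\Rightarrow\chi^2_k .$$
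4. *Let $\hat\theta_n^*$ be the MLE from a sample of $\gamma_{\Lambda_n}^{\hat\theta_n}(\cdot\mid\omega)$. Given the data, the law of $\sqrt{v_n}(\hat\theta^*_n-\hat\theta_n)$ converges weakly, in probability, to $N(0,\mathcal I^{-1})$.*
5. *If $\mu$ is ergodic, the conditional experiments $dP_{n,h}=e^{q_n(h)}d\mu$ are locally asymptotically normal. The MLE is a regular estimator in them and attains the bound in Hájek's convolution theorem.*

Part 1 is the "key assumption" of [9], on every bounded set of local parameters. In particular, in every dimension and for almost every activity and interaction strength, the MLE of an ergodic Strauss process is asymptotically normal and conditionally efficient.

To treat every parameter, put $B_\ell=Q_{\ell-R}$ for $\ell>R$ and define
$$
\sigma_\ell=\ell^{-d}E\operatorname{tr}K_{B_\ell},\qquad
\sigma=\sup\{\sigma_\ell:\ell>R\text{ a power of }2\}\in[0,\infty].
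$$
Thus $\sigma$ is the conditional Fisher information per unit volume.

**Theorem 2.** *Assume (A1)–(A4). Let $\theta\in\Theta$ be arbitrary and let $\mu\in\mathcal G(\theta)$ be ergodic.*

*(a) If $\sigma=\infty$, there is $h$ such that $q_n(sh)\to-\infty$ in probability for every $s\ne0$. If also $k=1$, then $\sqrt{v_n}(\hat\theta_n-\theta)\to0$ in probability.*

*(b) If $\sigma<\infty$, the conditional law of $X_n$ converges to $N(0,\mathcal I)$ as in Theorem 1. There are closed convex sets $C_n\ni0$, determined by the boundary configuration, such that*
$$\sqrt{v_n}(\hat\theta_n-\theta)=\Pi_{C_n}(\mathcal I^{-1}X_n)+o_P(1),$$
*where $\Pi$ is projection in the norm $(h^\top\mathcal Ih)^{1/2}$. Also*
$$2\bigl(l_n(\hat\theta_n)-l_n(\theta)\bigr)\le X_n^\top\mathcal I^{-1}X_n+o_P(1),$$
*so likelihood-ratio confidence regions have at least their nominal asymptotic coverage.*

*(c) The conclusions of Theorem 1 hold if and only if $q_n(h)=O_P(1)$ for every $h$.*

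**Scope.** The data come from a stationary Gibbs measure. We do not treat data generated in a finite window with a prescribed free or periodic boundary condition, nor estimation of the interaction range. Efficiency refers to the conditional experiments. We obtain no rate for the normal approximation, and we do not identify the faster-scale limits in case (a).

## 3. Separated blocks

Call two sets *separated* if their distance is at least $R$. The translates $B_\ell+z$, $z\in\ell\mathbb Z^d$, are pairwise separated. Put
$$\rho_\Lambda(t)=\kappa_\Lambda(t)-2\kappa_\Lambda(t/2),$$
which is nonnegative by convexity.

**Lemma 1.** *Let $A_1,\dots,A_m\subset\Lambda$ be pairwise separated, with union $A$. Given $\mathcal F_{A^c}$, the scores $S_{A_j}$ are independent and centred, with covariances $K_{A_j}$. With $W=S_\Lambda-\sum_jS_{A_j}$ and $\theta+t\in\Theta$,*
$$K_\Lambda=\sum_jE_\Lambda K_{A_j}+E_\Lambda WW^\top, \tag{2}$$
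$$\kappa_\Lambda(t)\ge\sum_jE_\Lambda\kappa_{A_j}(t), \tag{3}$$
$$e^{-\rho_\Lambda(t)}\le E_\Lambda\exp\Bigl(-\sum_j\rho_{A_j}(t)\Bigr). \tag{4}$$

*Proof.* Insert the configurations in $A_1,\dots,A_m$ one at a time. By (A2), $T_A=\sum_jT_{A_j}$, and $\gamma_A^\theta$ is the product of the $\gamma^\theta_{A_j}$, each of which depends only on $\omega_{A^c}$. This proves the first assertion and shows that $S_A=\sum_jS_{A_j}$.

The difference
$$T_\Lambda-T_A=T(\omega_{\Lambda^+\setminus A})-T(\omega_{\Lambda^+\setminus\Lambda})$$
is $\mathcal F_{A^c}$-measurable. Hence $W=E_AS_\Lambda$. Since $E_\Lambda E_A=E_\Lambda$, we have $E_\Lambda W=0$, and (2) is the decomposition of variance.

Conditional independence gives
$$
e^{\kappa_\Lambda(t)}=E_\Lambda e^{Y},\qquad Y=t\cdot W+\sum_j\kappa_{A_j}(t).
$$
Jensen's inequality yields (3). The same identity at $t/2$ reads
$$e^{\kappa_\Lambda(t/2)}=E_\Lambda\bigl[e^{Y/2}e^{-\sum_j\rho_{A_j}(t)/2}\bigr],$$
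and Cauchy–Schwarz yields (4). ∎

We also use the mean ergodic theorem. For $\ell\ge1$, let
$$\Gamma_{n,\ell}=\{z\in\ell\mathbb Z^d:Q_\ell+z\subset\Lambda_n\}.$$
These sets form a Følner sequence in $\ell\mathbb Z^d$, with cardinality at most $v_n/\ell^d$ and asymptotic to it. Let $\mathcal J_\ell$ be the σ-field of $\ell\mathbb Z^d$-invariant events. For $f\in L^1(\mu)$,
$$
\frac1{v_n}\sum_{z\in\Gamma_{n,\ell}}f\circ\tau_z\ \longrightarrow\ \langle f\rangle_\ell:=\ell^{-d}E[f\mid\mathcal J_\ell]\quad\text{in }L^1. \tag{5}
$$
For every bounded $\Lambda$, the limit is almost surely equal to an $\mathcal F_{\Lambda^c}$-measurable variable. Indeed, approximate it in $L^1$ by a local function and translate that function outside $\Lambda$ along $\ell\mathbb Z^d$. Thus $E_n$ treats such limits as constants.

## 4. The pressure controls the conditional likelihood

**Lemma 2.** *Let $\mu\in\mathcal G(\theta)$. For every $\theta'\in\Theta$, we have $L^{-d}c_{Q_L}(\theta',\omega)\to p(\theta')$ in $\mu$-probability.*

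*Proof.* Restricting the integral to configurations in $[R,L-R)^d$ gives $c_{Q_L}(\theta',\omega)\ge\log Z_{L-2R}(\theta')$. This proves the lower bound.

For the upper bound, let $\Sigma=([-R,L+R)^d\cap G)\setminus Q_L$ and $g(y)=\int w_{\theta'}(x+y)\,\lambda_{Q_L}(dx)$. Then
$$
\log g(\omega_\Sigma)=c_{Q_L}(\theta',\omega)+H_{\theta'}(\omega_\Sigma),\qquad \int g\,d\lambda_\Sigma=Z_{L+2R}(\theta').
$$
Since $c_\Sigma\ge0$, the conditional density of $\omega_\Sigma$ given $\mathcal F_{\Sigma^c}$ is at most $e^{H_{\theta,\Sigma}}$. Therefore
$$E\bigl[g(\omega_\Sigma)e^{-H_{\theta,\Sigma}(\omega)}\bigr]\le Z_{L+2R}(\theta').$$
By Markov's inequality, with probability at least $1-1/L$,
$$
c_{Q_L}(\theta',\omega)\le\log Z_{L+2R}(\theta')+\log L+H_{\theta,\Sigma}(\omega)-H_{\theta'}(\omega_\Sigma).
$$

Insert the unit cells of $\Sigma$ one at a time. Each of the last two terms becomes a sum of $O(L^{d-1})$ increments $H(\omega_{A\cup C})-H(\omega_A)$, where $C$ is a unit cell and $A$ is a union of unit cells. By (A2), only the cells of $A$ at distance less than $R$ from $C$ matter. Up to translation there are finitely many such increments, and each is integrable. Both terms are therefore $O(L^{d-1})$ in $L^1$. ∎

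The next inequality holds at every parameter and for every finite region.

**Proposition 3.** *If the Borel set $A$ is contained in a translate of $B_\ell$ and $\theta\pm t\in\Theta$, then*
$$
E\bigl[\kappa_A(t)+\kappa_A(-t)\bigr]\le\ell^dD(t). \tag{6}
$$
*Consequently, if $\theta$ is regular, then $\sigma<\infty$ and $\limsup_nE\psi_n(h)<\infty$ for every $h$.*

*Proof.* By stationarity we may assume $A\subset B_\ell$. Put $\delta_\Lambda=\kappa_\Lambda(t)+\kappa_\Lambda(-t)\ge0$. The centring terms cancel, so
$$
\delta_\Lambda=c_\Lambda(\theta+t,\omega)+c_\Lambda(\theta-t,\omega)-2c_\Lambda(\theta,\omega).
$$
By Lemma 2, $L^{-d}\delta_{Q_L}\to D(t)$ in probability.

Let $L$ be a multiple of $\ell$ and fix $m>0$. By (3),
$$
L^{-d}\delta_{Q_L}\ \ge\ L^{-d}\sum_{z\in\ell\mathbb Z^d\cap Q_L}E_{Q_L}\min(\delta_{A+z},m).
$$
The right side lies in $[0,m]$ and has expectation $\ell^{-d}E\min(\delta_A,m)$. Hence
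$$\ell^{-d}E\min(\delta_A,m)\le E\min(L^{-d}\delta_{Q_L},m)\to\min(D(t),m).$$
Letting $m\to\infty$ proves (6).

Suppose now that $D(t)\le C|t|^2$ near zero. As $s\to0$,
$$s^{-2}\bigl[\kappa_{B_\ell}(sh)+\kappa_{B_\ell}(-sh)\bigr]\to h^\top K_{B_\ell}h.$$
Fatou's lemma and (6) give $\sigma_\ell\le kC$ for all $\ell$.

Finally, $\Lambda_n$ lies in a translate of $B_{L_n}$ with $L_n^d=O(v_n)$. Since $\kappa\ge0$, inequality (6) gives $E\psi_n(h)\le L_n^dD(h/\sqrt{v_n})=O(1)$. ∎

## 5. Finite information forces a Gaussian score

Let $\nu_n$ be the conditional law of $X_n$ given $\mathcal F_{\Lambda_n^c}$. Below, $\|\cdot\|$ is the operator norm.

**Proposition 4.** *Suppose $\sigma<\infty$. Then $K_{\Lambda_n}/v_n$ converges in $L^1$ to a translation-invariant, almost surely positive definite matrix $\mathcal I$ that does not depend on the windows. Moreover $\nu_n$ converges weakly, in probability, to $N(0,\mathcal I)$.*

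*Proof.* Throughout, $\ell$ and $L$ are powers of two exceeding $R$.

**Step 1: an upper bound on the information.** Put $a(\Lambda)=E\operatorname{tr}K_\Lambda$. This is translation invariant, and by (2) it is superadditive over separated subsets. Since $B_{2\ell}$ contains $2^d$ separated translates of $B_\ell$, we have $\sigma_\ell\uparrow\sigma$.

Enclose $\Lambda_n$ in a translate of $B_L$ with $L^d\le Cv_n$, and fix $\ell$. For large $n$, that translate contains $(L/\ell)^d$ separated translates of $B_\ell$. At most $(v_n+o(v_n))/\ell^d$ of them fail to be separated from $\Lambda_n$. Apply superadditivity to $\Lambda_n$ together with the remaining blocks:
$$
a(\Lambda_n)+\sigma_\ell\bigl(L^d-v_n-o(v_n)\bigr)\le\sigma L^d .
$$
Thus $\limsup_na(\Lambda_n)/v_n\le\sigma_\ell+C(\sigma-\sigma_\ell)$. Letting $\ell\to\infty$ gives
$$\limsup_n a(\Lambda_n)/v_n\le\sigma. \tag{7}$$

**Step 2: approximation by blocks.** Define
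$$
U_{n,\ell}=\frac1{\sqrt{v_n}}\sum_{z\in\Gamma_{n,\ell}}S_{B_\ell+z},\qquad
V_{n,\ell}=\frac1{v_n}\sum_{z\in\Gamma_{n,\ell}}K_{B_\ell+z}.
$$
By (2),
$$
K_{\Lambda_n}/v_n=E_nV_{n,\ell}+E_n(X_n-U_{n,\ell})(X_n-U_{n,\ell})^\top. \tag{8}
$$
Taking expected traces and using (7), we obtain
$$
\limsup_nE|X_n-U_{n,\ell}|^2\le\sigma-\sigma_\ell. \tag{9}
$$

By (5), both $V_{n,\ell}$ and $E_nV_{n,\ell}$ converge in $L^1$ to $J_\ell=\langle K_{B_\ell}\rangle_\ell$. Hence (8) and (9) give
$$\limsup_nE\|K_{\Lambda_n}/v_n-J_\ell\|\le\sigma-\sigma_\ell.$$
It follows that $K_{\Lambda_n}/v_n$ is Cauchy in $L^1$. Its limit $\mathcal I$ satisfies
$$
\mathcal I\succeq J_\ell,\qquad E\|\mathcal I-J_\ell\|\le\sigma-\sigma_\ell. \tag{10}
$$
So $\mathcal I=\lim_\ell J_\ell$ does not depend on the windows, and it is $\mathcal F_{\Lambda_n^c}$-measurable up to null sets. Comparing the windows $\Lambda_n$ and $\Lambda_n+u$ shows that $\mathcal I\circ\tau_u=\mathcal I$ almost surely.

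**Step 3: positivity.** Take $\ell$ so large that, after translating $A_0$, we have $A_0^+\subset B_\ell$. Suppose that $b^\top K_{B_\ell}b=0$ for some boundary condition. Then $b\cdot T_{B_\ell}$ is conditionally almost surely constant. The constant is zero, because the empty configuration has positive probability.

Every admissible $x$ supported in $A_0$ has positive conditional density, and $T_{B_\ell}=T(x)$ for such $x$. By (A4), $b=0$. Thus $K_{B_\ell}$ is always positive definite. Therefore $J_\ell$ and $\mathcal I$ are almost surely positive definite.

**Step 4: the central limit theorem.** For independent centred real variables $\zeta_j$ with variances $s_j$, Taylor's formula gives
$$
\Bigl|\prod_jEe^{i\zeta_j}-e^{-\sum_js_j/2}\Bigr|\le\sum_j\Bigl(E\min(\zeta_j^2,|\zeta_j|^3)+\min(s_j,s_j^2)\Bigr).
$$
Fix $u\in\mathbb R^k$. Apply this to the summands of $u\cdot U_{n,\ell}$, conditionally on the complement of the blocks. With $Y=u\cdot S_{B_\ell}$ and $s=u^\top K_{B_\ell}u$, the expectation of the right side is at most
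$$
\eta_{n,\ell}=\ell^{-d}E\bigl[\min(Y^2,|Y|^3/\sqrt{v_n})+\min(s,s^2/v_n)\bigr].
$$
This tends to zero as $n\to\infty$, by dominated convergence. We conclude that
$$
E\bigl|E_ne^{iu\cdot X_n}-e^{-u^\top\mathcal Iu/2}\bigr|
\le|u|\,E|X_n-U_{n,\ell}|+\eta_{n,\ell}+\tfrac12|u|^2E\|V_{n,\ell}-\mathcal I\|.
$$
Let $n\to\infty$ and then $\ell\to\infty$. By (9) and (10), the left side tends to zero.

Integrate in $u$ against a Gaussian density. Every subsequence then has a further subsequence along which, almost surely, the characteristic functions converge for almost every $u$. Lévy's continuity theorem, which needs only almost-everywhere convergence to a characteristic function, gives $\nu_n\Rightarrow N(0,\mathcal I)$ almost surely along that subsequence. ∎

## 6. From the score to the estimator

The next lemma is deterministic.

**Lemma 5.** *Let $\nu_n$ be centred laws on $\mathbb R^k$ converging weakly to $N(0,\mathcal I)$, with $\mathcal I\succ0$. Let $\psi_n:\mathbb R^k\to[0,\infty]$ be their cumulant functions, and put $\psi(h)=h^\top\mathcal Ih/2$.*

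*(i) If $\sup_n\int e^{(r+1)|x|}\nu_n(dx)<\infty$, then $\psi_n\to\psi$ uniformly on $\{|h|\le r\}$, together with all derivatives.*

*(ii) Fix $a>0$ and put $C_n=\{\psi_n\le a\}$. Uniformly over $x^\top\mathcal I^{-1}x\le a/4$, the function $g_n(h)=h\cdot x-\psi_n(h)$ has a unique maximizer $\hat h_n(x)$ for large $n$, and*
$$
\hat h_n(x)-\Pi_{C_n}(\mathcal I^{-1}x)\to0,\qquad \max g_n\le\tfrac12x^\top\mathcal I^{-1}x+o(1).
$$

*Proof.* (i) For each multi-index $\alpha$, the functions $x^\alpha e^{h\cdot x}$ with $|h|\le r$ are uniformly integrable under the $\nu_n$ and equicontinuous on compact sets. So the moment generating functions and their derivatives converge uniformly. The moment generating functions are at least one, so we may take logarithms.

(ii) By a linear change of variables, assume $\mathcal I=\mathrm{Id}$. Then $|x|\le\sqrt a/2$. Fatou's lemma gives $\liminf\psi_n(h_n)\ge\psi(h)$ whenever $h_n\to h$. Equivalently,
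$$
\psi_n\ge\psi-o(1)\quad\text{uniformly on compact sets}. \tag{11}
$$

For large $n$, we therefore have $\psi_n>a$ and $g_n<0$ on the sphere $|h|=2\sqrt a$. By convexity and $\psi_n(0)=0$, both $C_n$ and $\{g_n\ge0\}$ lie inside this sphere. In particular, the centred law $\nu_n$ is not supported on a hyperplane, so $\psi_n$ is strictly convex where finite. It is also lower semicontinuous. Hence $C_n$ is closed and $g_n$ has a unique maximizer $\hat h_n$.

Since $g_n(\hat h_n)\ge0$, we have $\psi_n(\hat h_n)\le\hat h_n\cdot x\le a$. Thus $\hat h_n\in C_n$. The bound on $\max g_n$ follows from (11).

Fix $s\in(0,1)$. For $h\in C_n$, the function $y\mapsto e^{sh\cdot y}$ is bounded in $L^{1/s}(\nu_n)$. Uniform integrability and the boundedness of $C_n$ give
$$\sup_{h\in C_n}|\psi_n(sh)-\psi(sh)|\to0.$$
Put $g(h)=h\cdot x-|h|^2/2$ and $\pi_n=\Pi_{C_n}x$. Then
$$
g(\hat h_n)\ge g_n(\hat h_n)-o(1)\ge g_n(s\pi_n)-o(1)=g(s\pi_n)-o(1).
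$$
Letting $s\uparrow1$ gives $g(\pi_n)-g(\hat h_n)\le o(1)$. On the other hand, $\pi_n$ maximizes $g$ on the convex set $C_n$, so $g(\pi_n)-g(\hat h_n)\ge|\hat h_n-\pi_n|^2/2$. ∎

**Proof of Theorem 2(b).** Apply Lemma 5(ii) along the almost surely convergent subsequences from Proposition 4. For each fixed $a$, its conclusions hold in probability with $x=X_n$, on the event $X_n^\top\mathcal I^{-1}X_n\le a/4$.

The sequence $X_n$ is tight. A diagonal argument therefore gives the conclusions with $C_n=\{\psi_n\le a_n\}$, for some $a_n\to\infty$. In particular $\hat h_n(X_n)=O_P(1)$. With probability tending to one, $\theta+\hat h_n(X_n)/\sqrt{v_n}$ lies in $\Theta$, and by (1) it is the MLE. This argument does not use ergodicity. ∎

**Proof of Theorem 1.** By Proposition 3,
$$
\sigma<\infty\qquad\text{and}\qquad\psi_n(h)=O_P(1)\text{ for every }h. \tag{12}
$$
We use nothing else about $\theta$.

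*Part 1.* The assertion about $X_n$ is Proposition 4. Fix $r$ and put $M_n=E_ne^{(r+1)|X_n|}$. Then
$$M_n\le\sum_{\varepsilon\in\{\pm1\}^k}e^{\psi_n((r+1)\varepsilon)}=O_P(1).$$
Along a subsequence on which $\nu_n$ converges almost surely, apply Lemma 5(i) to the indices with $M_n\le m$. For each $j$, the $C^j$ distance between $\psi_n$ and $\psi$ on $\{|h|\le r\}$, multiplied by $1\{M_n\le m\}$, thus tends to zero in probability. Let $m\to\infty$ and use (1).

*Parts 2 and 3.* By part 1, $\psi_n(\mathcal I^{-1}X_n)=O_P(1)$. Hence $\mathcal I^{-1}X_n\in C_n$ with probability tending to one, and the preceding proof gives part 2. Parts 1 and 2 imply
$$
-\nabla^2l_n(\hat\theta_n)/v_n=\mathcal I+o_P(1),\qquad
2\bigl(l_n(\hat\theta_n)-l_n(\theta)\bigr)=X_n^\top\mathcal I^{-1}X_n+o_P(1).
$$
Since $\mathcal I$ is $\mathcal F_{\Lambda_n^c}$-measurable, $\mathcal I^{-1/2}X_n\Rightarrow N(0,\mathrm{Id})$. This proves part 3.

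*Parts 4 and 5.* Pass to a subsequence along which, almost surely, $\psi_n\to\psi$ locally uniformly. Fix such an $\omega$, and let $h_n\to h$. Under $\gamma_{\Lambda_n}^{\theta+h_n/\sqrt{v_n}}(\cdot\mid\omega)$, the statistic $X_n$ has cumulant function $\psi_n(h_n+\cdot)-\psi_n(h_n)$. It therefore converges in law to $N(\mathcal Ih,\mathcal I)$.

Lemma 5(ii) gives $\hat h_n(x)\to\mathcal I^{-1}x$ locally uniformly. Under these laws, then,
$$\hat h_n(X_n)-h_n\Rightarrow N(0,\mathcal I^{-1}).$$
As $h_n\to h$ was arbitrary, this convergence is uniform over bounded local parameters. Substituting the tight sequence $\sqrt{v_n}(\hat\theta_n-\theta)$ proves part 4.

Under $P_{n,h}$, the exterior of $\Lambda_n$ keeps its law and the interior is drawn from $\gamma_{\Lambda_n}^{\theta+h/\sqrt{v_n}}$. For ergodic $\mu$, part 1 is local asymptotic normality. Averaging the last display over the exterior shows that the MLE is regular, with limit $N(0,\mathcal I^{-1})$. The convolution theorem [15] says that the limit law of every regular estimator is this law convolved with a probability measure. ∎

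**Comparison with estimating equations.** Let $\mu$ be ergodic and $\theta$ regular. Suppose that $\Psi_n(\theta')\in\mathbb R^k$ has mean zero under $\gamma^{\theta'}_{\Lambda_n}(\cdot\mid\omega)$ for all $\theta'$ and $\omega$. Border-corrected pseudolikelihood and Takacs–Fiksel estimating functions have this property. Suppose also that this identity can be differentiated under the integral, and that at $\theta$
$$-E\nabla\Psi_n/v_n\to A,\qquad E\Psi_n\Psi_n^\top/v_n\to V,$$
with $A$ invertible. Differentiation gives $-E\nabla\Psi_n=E\Psi_nS_{\Lambda_n}^\top$. By Proposition 4, the normalized covariance of $(\Psi_n,S_{\Lambda_n})$ converges to
$$\begin{pmatrix}V&A\\A^\top&\mathcal I\end{pmatrix}\succeq0 .$$
Hence $A^{-1}VA^{-\top}\succeq\mathcal I^{-1}$. The sandwich covariance of any such estimator is at least the asymptotic covariance of the MLE.

## 7. The exceptional parameters

**Proof of Theorem 2(a).** If $\sigma=\infty$, some coordinate vector $h$ satisfies
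$$\sup_\ell\ell^{-d}E\,h^\top K_{B_\ell}h=\infty.$$
Every nonzero multiple of $h$ has the same property, so it suffices to treat $s=1$. Put $\rho_n=\rho_{\Lambda_n}(h/\sqrt{v_n})$. Since $E_ne^{q_n(h)/2}=e^{-\rho_n/2}$, it is enough to show that $\rho_n\to\infty$ in probability.

Fix $\ell$. For large $m$, define
$$
f_m=\min\Bigl\{m,\ \inf_{0<s\le1/m}s^{-2}\rho_{B_\ell}(sh)\Bigr\}.
$$
Then $f_m\uparrow h^\top K_{B_\ell}h/4$. When $v_n\ge m^2$, inequality (4) gives
$$
e^{-\rho_n}\le E_n\exp\Bigl(-\frac1{v_n}\sum_{z\in\Gamma_{n,\ell}}f_m\circ\tau_z\Bigr).
$$
By (5), the right side converges in $L^1$ to $e^{-g}$, where $g=\langle f_m\rangle_\ell$ is bounded. Thus $E(g-\rho_n)_+\to0$.

Using the grid $u+\ell\mathbb Z^d$ instead gives $E(g\circ\tau_u-\rho_n)_+\to0$ for each $u\in Q_\ell$. The average of $g\circ\tau_u$ over $u\in Q_\ell$ is translation invariant, so by ergodicity it equals $\ell^{-d}Ef_m$. Jensen's inequality and dominated convergence give
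$$E(\ell^{-d}Ef_m-\rho_n)_+\to0.$$
The constant $\ell^{-d}Ef_m$ can be made arbitrarily large, so $\rho_n\to\infty$ in probability.

If $k=1$, then for every $\varepsilon>0$ we have $q_n(\pm\varepsilon)<0=q_n(0)$ with probability tending to one. By concavity, the maximizer exists and lies in $(-\varepsilon,\varepsilon)$. ∎

**Proof of Theorem 2(c).** Necessity is immediate. Conversely, if every $q_n(h)$ is bounded in probability, part (a) forces $\sigma<\infty$. Then $X_n$ is tight, and $\psi_n(h)=h\cdot X_n-q_n(h)=O_P(1)$. This is (12). ∎

**Example: a normal score with a non-normal MLE.** Consider the Ising model on $\mathbb Z^2$ with a known, large inverse temperature $\beta$ and an unknown external field $\theta\in\mathbb R$. Let the true field be zero and let $\mu$ be the plus phase.

This measure is ergodic, has magnetization $m^*>0$, and has exponentially decaying covariances [6, Chapters 3 and 5]. The mean conditional variance is at most the variance, so $\sigma<\infty$. By Proposition 4, the score is asymptotically normal.

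Take the window $Q_L$, with total spin $M_L$. Reversing all its spins changes the interaction with the boundary by at most $8\beta L$. The conditional log partition functions at fields $b$ and $-b$, written in spin variables, therefore differ by at most $8\beta L$. It follows that
$$
0\le l(\hat\theta)-l(-\hat\theta)\le2\hat\theta M_L+8\beta L .
$$
Since $M_L/L^2\to m^*$ in probability,
$$L\hat\theta\ge-4\beta/m^*-o_P(1).$$
Here $\sqrt{v_n}=L$, so the normalized MLE has no nondegenerate normal limit. Thus Theorem 1 cannot hold at every parameter, and the projection in Theorem 2(b) can be nontrivial. Comets and Gidas [2] found related behaviour at the first-order transition of the Curie–Weiss model.

## 8. Nonlinear parametrizations

A curved model could lie entirely in the exceptional set of an exponential family containing it, so it needs a separate argument. Let $w_\theta=1_{\mathcal A}e^{H_\theta}$, and assume the following.

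- **(B1)** Conditions (A1) and (A2) hold for each $H_\theta$. Admissible configurations have a bounded number of points per unit cube.
- **(B2)** $H_\theta$ is $C^3$ in $\theta$. Its change on adding one point is bounded together with three derivatives, uniformly over admissible configurations and compact sets of parameters.
- **(B3)** For some bounded $A_0$, the map $\theta\mapsto H_\theta\in L^2(\mathcal A,\lambda_{A_0})$ is injective, and $T=\nabla_\theta H_\theta$ satisfies (A4) with this $A_0$ for every $\theta$.

These conditions cover smooth identifiable families of finite-state Markov fields with finite-range potentials. Now $l_n(\theta)=H_{\theta,\Lambda_n}-c_{\Lambda_n}(\theta,\omega)$, and $X_n$ is the normalized score.

**Theorem 3.** *Assume (B1)–(B3), and let $\hat\theta_n$ maximize $l_n$ on a compact convex set $\Theta_0\subset\Theta$. For almost every $\theta\in\Theta_0$ and every stationary Gibbs measure at $\theta$, the score $X_n$ has a conditional limit $N(0,\mathcal I)$ as in Theorem 1, and*
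$$q_n(h)=h\cdot X_n-\tfrac12h^\top\mathcal Ih+o_P(1)$$
*locally uniformly. Moreover $\sqrt{v_n}(\hat\theta_n-\theta)=\mathcal I^{-1}X_n+o_P(1)$, and Wilks' theorem holds.*

*Proof.* **The tangent family.** For $\theta\in\Theta_0$, the exponential family $w_\theta e^{t\cdot\nabla H_\theta}$, $t\in\mathbb R^k$, satisfies (A1)–(A4). At $t=0$ it has the same Gibbs measures and the same score as the original model at $\theta$. Its pressure $\tilde p_\theta$ is convex, and Taylor's formula gives
$$
|p(\theta+t)-\tilde p_\theta(t)|\le C|t|^2\qquad(\theta,\theta+t\in\Theta_0).
$$
Hence the continuous function $p+C|\cdot|^2$ is midpoint convex, and therefore convex. By Alexandrov's theorem, $\tilde p_\theta$ is regular at zero for almost every $\theta$. Fix such a $\theta$ in the interior of $\Theta_0$. Theorem 1 applies to its tangent family, whose local cumulant function we denote by $\psi_n$.

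**The remainder.** Put $M_n(\theta')=v_n^{-1}\nabla^2H_{\theta',\Lambda_n}$. Insert the unit cells of $\Lambda_n$ in lexicographic order. This expresses $M_n(\theta')$ as an average of translates of a bounded local function, plus a boundary error $o(1)$. By (5), $M_n(\theta')-E_nM_n(\theta')\to0$ in $L^1$. The $M_n$ are uniformly bounded and uniformly Lipschitz on $\Theta_0$, so
$$\varepsilon_n:=\sup_{\Theta_0}\|M_n-E_nM_n\|$$
is bounded and tends to zero in probability.

Whenever $\theta+h/\sqrt{v_n}\in\Theta_0$, Taylor's formula now gives
$$
q_n(h)=h\cdot X_n+r_n(h)-\phi_n(h),\qquad \phi_n(h)=\log E_ne^{h\cdot X_n+r_n(h)},
$$
where $E_nr_n(h)=0$ and $|r_n(h)|\le\varepsilon_n|h|^2$. By Cauchy–Schwarz,
$$
\bigl|e^{\phi_n(h)}-e^{\psi_n(h)}\bigr|\le e^{\psi_n(2h)/2}\bigl(E_n(e^{\varepsilon_n|h|^2}-1)^2\bigr)^{1/2}=o_P(1)
$$
locally uniformly. This proves the quadratic expansion.

**Tightness of the MLE.** The quantity $\phi_n(h)=-E_nq_n(h)$ is the relative entropy of $\gamma^\theta_{\Lambda_n}$ with respect to $\gamma^{\theta+t}_{\Lambda_n}$, where $t=h/\sqrt{v_n}$. Fix $\ell$ with $A_0^+\subset B_\ell$, after translating $A_0$.

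On $B_\ell$, the log likelihood ratio $u$ of $\theta+t$ to $\theta$ is uniformly bounded. The block relative entropy therefore satisfies
$$E_{B_\ell}(e^u-1-u)\ge cE_{B_\ell}u^2.$$
On admissible configurations supported in $A_0$, the conditional density is bounded below and $u-u(\emptyset)=H_{\theta+t}-H_\theta$. Since $\lambda_{A_0}$ is finite and has an atom at $\emptyset$,
$$
E_{B_\ell}u^2\ge c'\|H_{\theta+t}-H_\theta\|^2_{L^2(\mathcal A,\lambda_{A_0})}\ge c''|t|^2 .
$$
The last inequality uses (B3) and the compactness of $\Theta_0$. The positive constants do not depend on the boundary condition.

Apply the chain rule for relative entropy to the conditionally independent blocks $B_\ell+z$, $z\in\Gamma_{n,\ell}$. It gives $\phi_n(h)\ge c_0|h|^2$ for large $n$, with $c_0>0$, throughout the local parameter set. Thus $\hat h_n=\sqrt{v_n}(\hat\theta_n-\theta)$ satisfies
$$
0\le q_n(\hat h_n)\le|\hat h_n||X_n|-(c_0-\varepsilon_n)|\hat h_n|^2,
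$$
so $\hat h_n=O_P(1)$. Comparing $q_n(\hat h_n)$ with $q_n(\mathcal I^{-1}X_n)$ in the quadratic expansion gives $\hat h_n=\mathcal I^{-1}X_n+o_P(1)$. Substituting this back gives Wilks' theorem. ∎
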